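\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tO}{\tilde O}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\mix}{\operatorname{mix}}
\newcommand{\vn}{\varnothing}
\newcommand{\lc}{\lambda_{\rm c}}

\title{Gaussian scaling with logarithmic corrections for the critical\\
spread-out contact process at the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the critical contact process on $\Z^4$ with a fixed, sufficiently
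large infection range $L$. We prove that its two-point function obeys a local
central limit theorem, with total mass asymptotic to a constant times
$(\log t)^{1/6}$ and variance asymptotic to a constant times
$t(\log t)^{1/12}$. The survival probability is asymptotic to a constant times
$(\log t)^{1/2}/t$, and the population conditioned on survival is
asymptotically exponential. These are the logarithmic corrections predicted for
directed percolation in $4+1$ dimensions.

The proof is an induction on dyadic time scales. A mixing estimate for the
process conditioned on survival reduces the effect of short distances to a few
running constants. Their flow is then computed by inclusion-exclusion.
\end{abstract}

\section{Introduction and results}
\subsection{Introduction}
In the contact process, infected sites of $\Z^d$ recover at rate one and
transmit the infection at rate $\lambda$ to sites within range $L$. Van der
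Hofstad and Sakai \cite[Theorem 1.1]{HS04} used the lace expansion to prove
that, for $d>4$ and large $L$, the critical two-point function is asymptotically
Gaussian, with convergent total mass and a variance linear in time. Later work
treats the higher-point functions \cite{HS10}, the survival probability
\cite{HH13}, the higher spatial moments \cite{SS19} and the range \cite{HP20}.
At fixed $L$, all of these results require $d>4$.

For $d\le4$, Gaussian behaviour has been proved when the range diverges. This
is the setting of Durrett and Perkins \cite{DP99}, and of
\cite[Theorem 1.2]{HS04}, where $L$ grows like a power of the time horizon and
the infection rate depends on that horizon. At fixed range, mean-field
behaviour is not expected for $d<4$; see \cite{Sak02}. For $d=4$, Janssen and
Stenull \cite{JS04} predicted logarithmic corrections by field theory, and
Grassberger \cite{Gra09} tested them numerically.

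In this paper we prove the leading corrections for the spread-out model with
fixed $L$. Together with \cite{HS04}, this gives Gaussian scaling in every
dimension $d\ge4$. Logarithmic corrections at an upper critical dimension are
known for loop-erased walk \cite{Law95}, weakly self-avoiding walk
\cite{BBS15} and effectively long-range percolation \cite{Hut25}, among other
models. We know of no earlier proof for a finite-range contact process.

\subsection{The spread-out contact process and main results}
Let $d=4$, let $D$ be the uniform distribution on
$\{x\in\Z^4:0<\|x\|_\infty\le L\}$, and let $\sigma^2=\sum_x|x|^2D(x)$. Write
$\xi^A_t$ for the infected set at time $t$ when $\xi^A_0=A$, and
$\xi_t=\xi_t^{\{o\}}$, where $o$ is the origin. Infected sites recover at rate
$1$, and a healthy site $x$ is infected at rate
$\lambda\sum_{y\in\xi^A_t}D(x-y)$. Define
\[
\tau_t(x)=\P(x\in\xi_t),\qquad \hat\tau_t(k)=\sum_x\tau_t(x)\e^{ik\cdot x},
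\qquad \theta(t)=\P(\xi_t\ne\vn).
\]
The critical value $\lc$ satisfies $\lim_t\theta(t)>0$ for $\lambda>\lc$, and
$\int_0^\infty\hat\tau_t(0)\,dt<\infty$ for $\lambda<\lc$
(\cite{BG91}; see \cite[(1.5)]{HS04}). For $t\ge1$, let
\begin{equation}
g_0=\frac2{\pi^2\sigma^4},\qquad h(t)=1+6g_0\log t,\qquad
g(t)=\frac{g_0}{h(t)}\asymp\frac1{L^4+\log t}.
\end{equation}

\begin{thm}\label{t:main}
There is an $L_0$ such that, for $L\ge L_0$ and $\lambda=\lc$, there are
constants $A_1,A_2=1+O(L^{-1})$ with the following property. Put
$r_t^2=A_2\sigma^2t\,h(t)^{1/12}$. Then, for $t\ge L^3$,
\begin{gather}
\hat\tau_t(k/r_t)=A_1h(t)^{1/6}\big[\e^{-|k|^2/8}+O(g(t)^{1/4})\big],
 \label{e:m1}\\
\frac1{\hat\tau_t(0)}\sum_x|x|^2\tau_t(x)=r_t^2\big[1+O(g(t)^{1/4})\big],\\
\tau_t(x)=A_1h(t)^{1/6}\Big(\frac2{\pi r_t^2}\Big)^2
 \big[\e^{-2|x|^2/r_t^2}+O(g(t)^{1/4})\big].\label{e:m3}
\end{gather}
The errors are uniform in $L$, $t$, $x\in\Z^4$ and $k\in r_t[-\pi,\pi]^4$.
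\end{thm}

\begin{thm}\label{t:surv}
For $L\ge L_0$ and $\lambda=\lc$, there is an $A_3=1+O(L^{-1})$ such that
\[
\theta(t)=[A_3+o(1)]\,h(t)^{1/2}/t\qquad(t\to\infty).
\]
Conditionally on $\xi_t\neq\vn$, the variable
$|\xi_t|\,\theta(t)/\hat\tau_t(0)$ converges in law to an exponential variable
of mean one.
\end{thm}

Theorem~\ref{t:main} also locates the crossover. The uncorrected mean-field
asymptotics hold as long as $\log t=o(L^4)$, and fail once $\log t$ is of order
$L^4$. In comparison, \cite[Theorem 1.2]{HS04} covers times polynomial in $L$.
We do need $L$ to be large, and the error exponent $1/4$ is not expected to be
optimal.

Several ingredients have precedents. We locate $\lc$ by nested intervals, as in
the inductive method of \cite{HSl02,HS04}. Computing a real-space flow to first
and then to second order is the strategy of \cite{Hut25}, although in that
model the two-point function has no correction. The process seen from a typical
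infected site is studied in \cite{Swa09,SS14}, and \cite{SS14} uses a variance
formula like \eqref{e:branch}. Blanc-Renaudie \cite{BR26} controls local
correlations in percolation for $d>6$ through the mixing of a different Markov
chain. We use no estimates from these papers.

\section{Outline of the proof}
\subsection{Graphical representation}
We construct all the $\xi^A$ from Poisson recovery marks and infection arrows
\cite{Lig99}. This construction is invariant in law under time reversal. Hence,
with $\tilde\xi$ an independent copy,
\begin{equation}\label{e:dual}
\P(x\in\xi^A_{s+t})=\P(\xi^A_s\cap\tilde\xi^x_t\ne\vn),\qquad
\tau_{s+t}\le\tau_s*\tau_t .
\end{equation}
We use the BK inequality \cite{BG91}: the probability that given connections
occur along disjoint paths is at most the product of their probabilities.
Disjoint paths arise as follows.
\begin{itemize}
\item[(D)] If $(x,0)$ is connected to a target and $(x',0)$ is not, then every
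path from $(x',0)$ is disjoint from every path from $(x,0)$ to the target.
\end{itemize}

Let $\Lambda(R)=\{x\in\Z^4:|x|\le R\}$. A point $y$ of a set is
\emph{$R$-first} if no lexicographically smaller point of the set lies in
$y+\Lambda(R)$. A finite nonempty set has an $R$-first point, and distinct
$R$-first points are more than $R$ apart.

We write $\tau_t(y_1,\dots,y_k)=\P(y_1,\dots,y_k\in\xi_t)$, and $\mu^A_t$ for
the law of $\xi^A_t$ restricted to nonempty sets, with $\mu_t=\mu_t^{\{o\}}$.
For measures, $\|\cdot\|$ is the $\ell^1$ norm. Finally,
$p_v(x)=(2\pi v)^{-2}\e^{-|x|^2/2v}$. By Poisson summation, lattice sums of
Gaussians of variance at least $v$ agree with the corresponding integrals up to
$O(\e^{-cv})$. We use this without comment.

\subsection{Running constants and induction hypotheses}
Define
\begin{gather*}
m(t)=\hat\tau_t(0),\qquad f_t=\tau_t/m(t),\qquad v(t)=\sum_xx_1^2f_t(x),
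\qquad b(t)=v(t)/t,\\
\kappa(t)=\log\frac{m(t)}{m(t/2)},\qquad
a(t)=\frac{m(t/2)^2}{m(t)}=m(t)\e^{-2\kappa(t)}.
\end{gather*}
The law of the process seen from a typical infected site is
\[
Q_t(\cdot)=\frac1{m(t)}\sum_y\P(y\in\xi_t,\ \xi_t-y\in\cdot).
\]
Let $\rho_t(z)$ and $\rho_t(z,z')$ be the $Q_t$-probabilities that the set
contains $z$, respectively $z$ and $z'$. Let $J=\ind_{\{o\}}+\lambda D$. For
$e\in\Z^4$ and sets $A,B,B'$ containing $o$, define their overlap
\[
\cO=\big(A\cap(e+(B\cup B'))\big)\setminus(\{o\}\cap\{e\}).
\]
The effective branching rate and the effective coupling are
\begin{equation}
V(t)=\sum_eJ(e)\,Q_{t/2}^{\otimes3}(\cO=\vn),\qquad
G(t)=\frac{V(t)^2a(t)^3}{32\pi^2b(t)^2}.
\end{equation}
Let $\mix(s,u)$ be the $\ell^1$ distance between the law of $(\xi_s,\xi_u)$
given $\xi_u\ne\vn$ and the product of its marginals. Put
\[
\ell(t)=\log(1/g(t)),\qquad \eta(t)=g(t)^{3/5}+t^{-1/2},\qquad
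t_*=\exp(\ell(1)^{100}).
\]
We call the times $2^jL$, $j\ge0$, \emph{dyadic}. For dyadic $T$, the
hypothesis $H(T)$ consists of the following statements, where $K$ is an
absolute constant chosen in Section~\ref{s:surv}.
\begin{itemize}
\item[(H1)] $|\kappa(t)|\le\eta(t)$ for dyadic $t\le T$.
\item[(H2)] For dyadic $t\le T$, the following three numbers lie in $[1/2,2]$:
\begin{equation}\label{e:three}
a(t)h(t)^{-1/6},\qquad 4\sigma^{-2}b(t)h(t)^{-1/12},\qquad
\tfrac12V(t)h(t)^{2/3}.
\end{equation}
\item[(H3)] For dyadic $t\le T$ and $s\in[t/2,t]$,
\begin{gather*}
\Big|\log\frac{m(s)}{m(t)}\Big|+\Big|\log\frac{b(s)}{b(t)}\Big|\le10\eta(t),\\
\|f_s-p_{v(s)}\|_\infty\le\frac{\eta(s)}{v(s)^2},\qquad
\sum_xf_s(x)\e^{x_1/\sqrt{v(s)}}\le2 .
\end{gather*}
\item[(H4)] $\theta(t)\le Kh(t)^{1/2}/t$ for dyadic $t\le T$.
\item[(H5)] $\mix(s,u)\le\exp(-X^{1/3})$ if $t_*\le u\le T/8$ and
$X=\log(u/s)\in[\ell(u)^3,\ell(u)^{65}]$.
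\end{itemize}

\paragraph{Conventions.} The symbols $m,v,b,a,V,G,g,h,\ell,\eta$ without an
argument denote values at time $T$. Constants $c,C$ do not depend on
$L,\lambda,T$ or $K$, and $L$ is large given $K$. We write $\tO(x)$ for
$O(\ell^Cx)$. An $o(1)$ term tends to zero as $T\to\infty$, uniformly in
$L\le T$ and $\lambda$. It is therefore small when $L$ is large.

\subsection{Reduction to three propositions}
\begin{prop}[Initialization]\label{p:init}
There is a closed interval $I_0$, within $O(L^{-3/2})$ of $1$, such that $H(L)$
holds for $\lambda\in I_0$, and $\kappa(L)$ equals $-\eta(L)$ and $\eta(L)$ at
the two endpoints. The numbers \eqref{e:three} are $1+O(L^{-1})$ at $t=L$.
\end{prop}

\begin{prop}[Flow]\label{p:flow}
Assume $\lambda\in I_0$ and $H(T)$. If $T<t_*^2$, the numbers \eqref{e:three}
are $1+O(L^{-1})$ at $t=2T$. If $T\ge t_*^2$, then, up to errors $O(g^{5/4})$,
\begin{equation}\label{e:flow}
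\log\frac{a(2T)}{a(T)}=G\log2,\qquad
\log\frac{b(2T)}{b(T)}=\tfrac12G\log2,\qquad
\log\frac{V(2T)}{V(T)}=-4G\log2.
\end{equation}
\end{prop}

\begin{prop}[Advancement]\label{p:adv}
Assume $\lambda\in I_0$ and $H(T)$. Then $\kappa(2T)=2\kappa(T)+o(\eta)$, and
(H3)--(H5) hold with $2T$ in place of $T$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main} assuming
Propositions~\ref{p:init}--\ref{p:adv}]
Assume $H(T)$, so that Proposition~\ref{p:flow} applies at all dyadic $t\le T$.
By (H2), $G(t)\asymp g(t)$. Since $2(-4)+3-2\cdot\frac12=-6$, \eqref{e:flow}
gives
\[
G(2t)^{-1}=G(t)^{-1}+6\log2+O(g(t)^{1/4})\qquad(t\ge t_*^2).
\]
At the first dyadic $t\ge t_*^2$ we have $G(t)=g(t)[1+O(L^{-1})]$, and
$L^{-1}\asymp g(t)^{1/4}$. Summing yields $G(t)=g(t)+O(g(t)^{5/4})$. Also
$\log(h(2t)/h(t))=6g(t)\log2+O(g(t)^2)$. Hence, from $t_*^2$ on, the logarithm
of each number in \eqref{e:three} changes by $O(g(t)^{5/4})$ between $t$ and
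$2t$. The sum of these errors over dyadic $t\ge s$ is $O(g(s)^{1/4})$. The
three numbers therefore remain $1+O(L^{-1})$, which advances (H2).

Suppose that $H(T)$, $T=2^jL$, holds on a closed interval $I_j$, with
$\kappa(T)=\pm\eta(T)$ at the two endpoints. By Proposition~\ref{p:adv},
$\kappa(2T)$ exceeds $\eta(2T)$ at one endpoint and is below $-\eta(2T)$ at the
other. Since $m(t)$ is continuous in $\lambda$, there is a subinterval
$I_{j+1}$ with the same properties at time $2T$. For
$\lambda\in\bigcap_jI_j$ we have $\theta(t)\to0$ and $\int m(t)\,dt=\infty$, so
$\lambda=\lc$.

Thus $H(T)$ holds for all $T$ at $\lc$. The numbers \eqref{e:three} converge,
with error $O(g(t)^{1/4})$, to limits $A_1,A_2,A_4=1+O(L^{-1})$. By (H1) and
(H3), the asymptotics of $a$ and $b$ carry over to $m(t)$ and $b(t)$ at all
times. The last two bounds in (H3) give
$\|f_t-p_{v(t)}\|_1\le C\eta(t)\log^4(1/\eta(t))$, which is $O(g(t)^{1/4})$ for
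$t\ge L^3$. Now \eqref{e:m1}--\eqref{e:m3} follow.
\end{proof}

Section~\ref{s:cons} shows that (H5) makes the process look the same near any
few infected sites. Section~\ref{s:int} uses this to bound intersections of
independent copies. Proposition~\ref{p:flow} is proved in Section~\ref{s:flow}.
Proposition~\ref{p:adv} and Theorem~\ref{t:surv} are proved in
Section~\ref{s:ind}.

\section{Consequences of the induction hypotheses}\label{s:cons}
\subsection{A branching formula}
Fix $t$ and consider the martingales $M^y_r=\P(y\in\xi_t\mid\xi_r)$, $r\le t$.
Write $A=\xi_r$ and $u=t-r$. A site $w$ flips at rate
$\sum_{x\in A}J(w-x)\ind\{x=w\text{ or }w\notin A\}$. By \eqref{e:dual}, all
the $M^y$ then jump in the same direction, by
\[
\nabla^y_w=\P\big(\tilde\xi^y_u\cap(A\cup\{w\})=\{w\}\mid A\big)\le\tau_u(y-w).
\]
Computing $\E[M^y_tM^{y'}_t]$ from the jumps gives
\begin{equation}\label{e:branch}
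\tau_t(y,y')=\tau_t(y)\tau_t(y')+\int_0^tF_u(y,y')\,du,\quad
F_u(y,y')=\sum_{x,e}J(e)\,\P(x\in A,\,x+e\in B\cap B',\,\cO=\vn).
\end{equation}
Here $A,B,B'$ are independent copies of $\xi_{t-u},\xi^y_u,\xi^{y'}_u$, and
$\cO$ is the overlap of $A-x$, $B-x-e$ and $B'-x-e$. In particular,
\begin{gather}
F_u(y,y')\le\sum_w(J*\tau_{t-u})(w)\,\tau_u(y-w)\,\tau_u(y'-w),\label{e:tree}\\
\|F_u\|_1=m(t-u)m(u)^2\sum_eJ(e)\,(Q_{t-u}\otimes Q_u\otimes Q_u)(\cO=\vn).
\label{e:Fmass}
\end{gather}

\subsection{Short times}
\begin{lem}\label{l:bare}
Let $L\le T\le t_*^2$. Suppose that $m(t)\asymp1$ and
$\tau_t(x)\le\e^{-t}\ind\{x=o\}+CL^{-4}(1+t)^{-2}$ for $t\le T$. Then
\[
\sum_{z\ne o}\rho_t(z)^2=\tO(g)\quad(t\le T),\qquad
\sum_{y\ne y'}\tau_t(y,y')^2=\tO(g)(L^2T)^{-2}\quad(T/2\le t\le T).
\]
For $r,u\le T$,
$\sum_eJ(e)(Q_r\otimes Q_u\otimes Q_u)(\cO=\vn)=1+\lambda-\tO(g^{1/2})$.
\end{lem}

\begin{proof}
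The right side of \eqref{e:tree} has $\ell^1$ norm $O(1)$. If $y\ne y'$, one of
$y-w$ and $y'-w$ is nonzero. So its sum over $y$, at fixed $y'-y\neq o$, is at
most $CL^{-4}(1+u)^{-2}$. If $t\ge T/2$, each value with $y\ne y'$ is at most
$CL^{-4}(1+u)^{-2}(L^2T)^{-2}$, as is seen by treating $u\le t/2$ and $u>t/2$
separately. The product term in \eqref{e:branch} obeys these bounds with $u=t$.
Use $\|F\|_2^2\le\|F\|_1\|F\|_\infty$ and integrate the $\ell^2$ norms over
$u$. Since $L^{-4}\log^2T=\tO(g)$, the first two claims follow. The third
follows from the first, because $\cO\ne\vn$ has probability at most
$2\sum_{z\notin\{o\}\cap\{e\}}\rho_r(z)\rho_u(z-e)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:init}]
Let $|\lambda-1|\le1/L$ and $t\le L$. Let $\bar\tau_t$ be $\e^{(\lambda-1)t}$
times the law of the rate-$\lambda$ random walk with steps $D$. The forward
equation gives
\[
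\bar\tau_t-\tau_t=\int_0^t\bar\tau_{t-s}*\beta_s\,ds,\qquad
\beta_s(x)=\lambda\sum_yD(x-y)\tau_s(x,y).
\]
By \eqref{e:branch}--\eqref{e:tree}, $\beta_s\le CL^{-4}(1+s)J*\bar\tau_s$.
Hence
\begin{equation}\label{e:brw}
0\le\bar\tau_t-\tau_t\le CL^{-2}J*\bar\tau_t .
\end{equation}
We have $1-\hat D(k)=\sigma^2|k|^2/8+O(L^4|k|^4)$. Also
$1-\hat D(k)\ge c(1\wedge L^2|k|^2)$ on $[-\pi,\pi]^4$, and
$\|D\|_2^2\le CL^{-4}$. Fourier inversion gives the hypothesis of
Lemma~\ref{l:bare}, and the local limit theorem for the walk with error
$O(L^{-4}t^{-3})$ when $t\ge L/2$. By \eqref{e:brw},
\[
m(t)=\e^{(\lambda-1)t}[1+O(L^{-2})],\qquad
b(t)=\tfrac14\lambda\sigma^2[1+O(L^{-2})].
\]
For $t\in[L/2,L]$, the exponential moment in (H3) is $\e^{1/2}+O(L^{-1})$.

Since $\kappa(L)=(\lambda-1)L/2+O(L^{-2})$ and $\eta(L)\asymp L^{-1/2}$, we can
choose $I_0$ so that (H1) holds, with the stated endpoint values. Then (H2) and
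(H3) follow from the above and Lemma~\ref{l:bare}. Domination by a branching
process gives $\theta(t)\le C/(1+t)$, and hence (H4). Finally, (H5) is void.
\end{proof}

\subsection{Elementary bounds}
From now on we assume $\lambda\in I_0$ and $H(T)$. Then
\[
m\asymp a\asymp h^{1/6}\le g^{-1/6},\quad b\asymp L^2h^{1/12},\quad
V\asymp h^{-2/3},\quad G\asymp g,\quad \log T\le 1/g.
\]
The hypotheses and the short-time estimates give, for $t\le T$,
\begin{equation}\label{e:el1}
c\le m(t)\le Cm,\qquad \tau_t(x)\le\e^{-t}\ind\{x=o\}+\frac{CmL^{-4}}{(1+t)^2},
\qquad\theta(t)\le\frac{g^{-1}}{1+t}.
\end{equation}
In particular, Lemma~\ref{l:bare} applies if $T\le t_*^2$. For $s\le t$ and
$L/2\le t\le T$,
\begin{equation}\label{e:tail}
\sum_x\tau_s(x)\e^{c|x|/\sqrt{v(t)}}\le Cm,\qquad
\tau_t(x)\le Cm^2v(t)^{-2}\e^{-c|x|/\sqrt{v(t)}}.
\end{equation}
The second bound follows from the first and $\tau_t\le\tau_{t/2}*\tau_{t/2}$.

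The martingale $X_r=\sum_yM^y_r\le Cm|\xi_r|$ jumps by at most $Cm$, at rate at
most $3|\xi_r|$. Hence
$\E|\xi_t|^k\le Cm^k(1+\int_0^t\E|\xi_r|^{k-1}dr)$ for $2\le k\le6$. It follows
that
\begin{equation}\label{e:mom}
\E|\xi_t|^k\le g^{-C}(1+t)^{k-1}\quad(k\le6),\qquad
\theta(t)\ge\frac{m(t)^2}{\E|\xi_t|^2}\ge\frac{g^C}{1+t}.
\end{equation}

If $T\ge t_*$, then $\ell^{66}\le\frac12\log T$. We call
$[T\exp(-\ell^{66}),T]$ the \emph{window}. For $t$ in the window,
$g(t)\asymp g$ and $\eta(t)\asymp g^{3/5}$, and (H3) gives
\begin{equation}\label{e:win}
\frac{m(t)}m,\ \frac{b(t)}b=1+\tO(\eta),\qquad
\|f_t-p_{bt}\|_1+(bt)^2\|f_t-p_{bt}\|_\infty=\tO(\eta).
\end{equation}

\subsection{Local structure}
For $i\ge0$, let
\[
N_i=\exp(\ell^{4^i}),\qquad R_i^2=TN_i^{-5},
\]
so that $N_0=1/g$. For $i=1,2,3$, the symbol $\delta_i$ denotes any quantity
that is $O(\exp(-c(\log N_i)^{1/3}))$. The scales are chosen so that
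\begin{equation}\label{e:rule}
N_i^{-c},\quad \delta_i^{\,c}\quad\text{and}\quad N_{i-1}^C\,\delta_i
\quad\text{are again of the form }\delta_i .
\end{equation}
In the rest of this section, $T\ge t_*^2$.

We begin with two crude bounds. An infected site stays infected for unit time
with probability $\e^{-1}$. So, for $L\le u\le T/2$ and $r^2\ge g^{-5}u$,
\eqref{e:tail} and $v(u+1)\le u/g$ give
\begin{equation}\label{e:loc}
\P(\exists s\le u:\xi_s\not\subset\Lambda(r/5))
\le\e\int_0^{u+1}\sum_{|x|>r/5}\tau_s(x)\,ds\le CmT\e^{-c/g^2}\le T^{-200}.
\end{equation}
Similarly, $\sum_{|x|>T}\tau_t(x)\le T^{-200}$ for $t\le T$. Next, let
$R_3^2\le r^2\le s/2\le T/2$. By duality,
$\P(x\in\xi^{\Lambda(r)}_{r^2})\le\theta(r^2)$. Using this for
$|x|\le g^{-3}r$, and \eqref{e:tail} otherwise, gives
$\E|\xi^{\Lambda(r)}_{r^2}|\le g^{-C}r^2$. Therefore
\begin{equation}\label{e:ball}
\P(\xi^{\Lambda(r)}_s\ne\vn)\le g^{-C}r^2\,\theta(s-r^2)\le g^{-C}r^2/s .
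\end{equation}

\begin{lem}\label{l:sep}
Let $i\in\{1,2\}$, $k\in\{2,3\}$ and $R_i^2\le t\le T$. If $y_1,\dots,y_k$ are
at mutual distances at least $R_i/2$, then
\[
\tau_t(y_1,\dots,y_k)\le g^{-C}t^{-2}R_i^{-2(k-1)},\qquad
\rho_t(y_2-y_1,\dots,y_k-y_1)\le g^{-C}R_i^{-2(k-1)}.
\]
If $|z|\ge R_1/2$ and $R_1^2\le t\le T$, the $Q_t$-probability of meeting
$z+\Lambda(R_2)$ is $\delta_2$.
\end{lem}

\begin{proof}
Take $r=R_i/3$ and $u=g^5r^2$. By \eqref{e:loc}, outside an event of
probability $CT^{-200}$, all backward paths of duration $u$ from each $y_j$
stay within $r/5$ of $y_j$. The path to $y_1$ and the final segments of the
paths to the other $y_j$ are then disjoint. By the BK inequality,
\[
\tau_t(y_1,\dots,y_k)\le\tau_t(y_1)\theta(u)^{k-1}+CT^{-200}.
\]
This gives the first bound. Summing over translates with $|y_1|\le T$ gives the
second. For the last claim, take $i=1$, replace $y_2$ by a ball, and use
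\eqref{e:ball} in place of $\theta(u)$.
\end{proof}

The \emph{picture} of a set $A$ at $y$, at level $i$, is
$(A-y)\cap\Lambda(3R_i)$. Let $S_t=\{x:\xi^x_t\ne\vn\}$.

\begin{lem}\label{l:local}
For $i=1,2,3$ there is a probability measure $Q^{(i)}$ on pictures with the
following properties.
\begin{enumerate}
\item[(a)] For $t\in[T/N_i,2T]$, the joint law of the picture of $S_t$ at $o$
and of $\xi_t$, restricted to $\xi_t\ne\vn$, is within $\delta_i/t$ of
$Q^{(i)}\otimes\mu_t$.
\item[(b)] For $t\in[TN_i^{-3},T]$ and finite $A$,
\[
\sum_y\big\|\P(y\in\xi^A_t,\ \text{picture at }y\in\cdot)
-\P(y\in\xi^A_t)Q^{(i)}\big\|\le\delta_i|A|.
\]
\item[(c)] For $t\in[T/N_i,T]$ and $k=2,3$,
\[
\sum_{y_1,\dots,y_k}\big\|\P(y_1,\dots,y_k\in\xi_t,\ \text{pictures}\in\cdot)
-\tau_t(y_1,\dots,y_k)(Q^{(i)})^{\otimes k}\big\|\le\delta_it^{k-1}.
\]
\item[(d)] For $t\in[T/N_i,T]$ and a function $\phi$ of the picture with
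$|\phi|\le C$ and $Q^{(i)}$-mean zero,
$\E|\sum_{y\in\xi_t}\phi(\xi_t-y)|\le\delta_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $N=N_i$, $\Lambda=\Lambda(3R_i)$, $s=TN^{-4}$ and $u=TN^{-3}$. Let
$Y=S_s\cap\Lambda$, and let $Q^{(i)}$ be the law of $Y$ given $\xi_u\ne\vn$.
For $B\ne\vn$, put
\[
\varsigma(B)=\|\P(Y\in\cdot,\,\xi_u=B)-\mu_u(B)Q^{(i)}\|\le2\mu_u(B).
\]
Given $\xi_s$, the sets $Y$ and $\xi_u$ are independent. Hence
$\sum_B\varsigma(B)\le\theta(u)\mix(s,u)$. By (H5), \eqref{e:mom} and the
Cauchy--Schwarz inequality,
\begin{equation}\label{e:M}
\sum_B|B|\,\varsigma(B)\le\delta_i.
\end{equation}

Consider any target at a time $t\ge u$. By (D), the BK inequality and
\eqref{e:ball}, the following holds conditionally on $o$ being connected to the
target. Except with probability $g^{-C}/N$, the set of points of $\Lambda$
connected to the target equals $Y$.

For (a), the target is the whole time slice. Combine the last statement with
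\eqref{e:M}, the Markov property at time $u$, and
$\P(\xi^B_{t-u}\ne\vn)\le|B|\theta(t-u)$.

For (b) with $t=u$, reverse time, so that the target is $A-y$. Then use
\eqref{e:M} and $\sum_y\ind\{B\cap(A-y)\ne\vn\}\le|A||B|$. For $t>u$, apply
this with the random initial set $\xi^A_{t-u}$.

For (c), let $r^2=TN^{-2}$. By \eqref{e:tree} and \eqref{e:el1}, the expected
number of pairs in $\xi_t$ within distance $r$ is at most
\[
g^{-C}\int_0^\infty\big(1\wedge r^4(1+u')^{-2}\big)du'\le g^{-C}t/N.
\]
By the Cauchy--Schwarz inequality and \eqref{e:mom}, the tuples containing such
a pair contribute $\delta_it^{k-1}$. So do the tuples with some $|y_j|>T$.

For the remaining tuples, condition on $\xi_{t-u}=A$. During the last $u$ time
units, retain for each $j$ only the paths within distance $r/3$ of $y_j$. By
\eqref{e:loc}, this changes the pictures with probability at most $T^{-100}$,
and it makes them independent. Thus the conditional law is, up to
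$CT^{-100}$, a product of $k$ measures to which (b) applies. Replacing them one
at a time costs $k\delta_i|A|(Cm|A|)^{k-1}$ in total. Averaging over $A$ with
\eqref{e:mom} proves (c).

For (d), the second moment is at most $\delta_it$ by (c), and the sum vanishes
outside an event of probability $\theta(t)\le g^{-1}/t$.
\end{proof}

\section{Bounds on intersections}\label{s:int}
For $T\ge t_*^2$ and independent pictures $A,B,B'$ with law $Q^{(i)}$, define
\[
q_i=\P(o\text{ is $R_i$-first in }A\cap B),\qquad
V_i(e)=J(e)\,\P(\cO\cap\Lambda(R_i)=\vn),\qquad V_i=\sum_eV_i(e).
\]
We will show that, for an absolute constant $C_*$,
\begin{equation}\label{e:prov}
q_3m\le2,\qquad V_3\le C_*V.
\end{equation}
We assume \eqref{e:prov} in Lemmas~\ref{l:L2}--\ref{l:vertex}, and verify it
afterwards by induction on $T$.

Let $F^i_u$ be $F_u$ with $\cO=\vn$ weakened to $\cO\cap\Lambda(R_i)=\vn$, and
let
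\[
\bar F^i_u(y,y')=\sum_w(V_i(\cdot)*\tau_{t-u})(w)\,\tau_u(y-w)\,\tau_u(y'-w).
\]
Applying Lemma~\ref{l:local}(b) to each of $A,B,B'$ gives
\begin{equation}\label{e:Fbar}
F_u\le F^i_u,\qquad\|F^i_u-\bar F^i_u\|_1\le\delta_i
\qquad(u,\,t-u\ge T/N_i).
\end{equation}
Below, $\sum'$ is a sum restricted so that the points involved are at mutual
distances at least $R_2/2$. For $\rho_t$, these points include $o$.

\begin{lem}\label{l:L2}
Let $T\ge t_*^2$ and $t\in[T/N_2,T]$. Then
\[
\textstyle\sum'\rho_t(z)^2=\tO(gm),\qquad\sum'\rho_t(z,z')^2=\tO(g^2m^2).
\]
If $t\ge T/2$, then also $\sum'\tau_t(y,y')^2=\tO(gm^3)v^{-2}$.
\end{lem}

\begin{proof}
By \eqref{e:branch} and \eqref{e:Fbar}, for every $t\le T$,
\begin{equation}\label{e:two}
\tau_t(y,y')\le\int\bar F^3_u(y,y')\,du+E_2(y,y'),\qquad
\|E_2\|_1\le\delta_3T,
\end{equation}
where the integral is over $u$ with $u,t-u\ge T/N_3$. The function $\bar F^3_u$
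is a probability distribution multiplied by at most $CVm^3$. Under this
distribution, $y'-y$ has law $f_u*f_u\le C(bu)^{-2}$. Its contribution to
$\rho_t$ thus has $\ell^2$ norm at most $CVm^2/(bu)$. The integral over $u$ is
$\tO(Vm^2/b)$, and $V^2m^4/b^2\asymp gm$. If $t\ge T/2$, the distribution
itself is at most $Cv^{-2}(bu)^{-2}$, which gives the last bound in the same
way.

For three points, the jumps of the martingales give
\[
\tau_t(y_1,y_2,y_3)=\prod_j\tau_t(y_j)+\int_0^t\E\sum_w(\text{flip rate at }w)
\Big[\sum_{\rm cyclic}\nabla^{y_1}_w\nabla^{y_2}_wM_r^{y_3}
\pm\prod_j\nabla_w^{y_j}\Big]dr.
\]
The two products contribute at most $g^{-C}T$ in $\ell^1$. The times $r$ within
$T/N_3$ of $0$ or $t$ contribute $\delta_3T^2$. For other $r$, bound
$M_r^{y_3}$ by the expected number of $R_3$-first points $x'$ of
$\xi_r\cap\tilde\xi^{y_3}_u$, and weaken $\cO=\vn$ as in $F^3_u$. Apply
Lemma~\ref{l:local}(c) to $\xi_r$, and part (b) to the three copies of duration
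$u=t-r$. Up to $\delta_3T$ in $\ell^1$, each cyclic term is at most
\[
q_3\sum_{x,x',e}V_3(e)\,\tau_r(x,x')\,\tau_u(y_1-x-e)\,\tau_u(y_2-x-e)\,
\tau_u(y_3-x').
\]
Insert \eqref{e:two} for $\tau_r(x,x')$, with integration variable $u'$. Up to
an error $E_3$ with $\|E_3\|_1\le\delta_3T^2$, we obtain an integral over
$u,u'\ge T/N_3$ of probability distributions multiplied by at most
$Cq_3V^2m^6\le CV^2m^5$. Under each of them, the pair $(y_2-y_1,y_3-y_1)$ has
point probabilities at most $C(bu)^{-2}(bu')^{-2}$. The contribution to
$\rho_t(z,z')$ thus has $\ell^2$ norm at most
\[
CV^2m^4\iint\frac{du\,du'}{b^2uu'}=\tO(gm).
\]

It remains to treat the errors $E_k$. We may truncate them at the bounds of
Lemma~\ref{l:sep}. Their squared $\ell^2$ contributions to $\rho_t$ are then at
most $\delta_3T^{k-1}g^{-C}R_2^{-2(k-1)}=\delta_3$, by \eqref{e:rule}. The
contribution to $\sum'\tau_t(y,y')^2$ is $\delta_3T^{-2}$.
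\end{proof}

Put $q=q_2$ if $T\ge t_*^2$, and $q=1$ otherwise.

\begin{lem}\label{l:semi}
For $s,t\in[T/2,T]$, the difference $E=\tau_{s+t}-q\,\tau_s*\tau_t$ satisfies
\[
v^2\|E\|_\infty+\sum_x(1+|x|^4v^{-2})|E(x)|=\tO(g^{2/3})\,m.
\]
Consequently,
\begin{equation}\label{e:qm}
qa=1+\tO(g^{2/3}),\qquad \log(qm)=2\kappa(T)+\tO(g^{2/3})=O(\eta).
\end{equation}
\end{lem}

\begin{proof}
Let $T\ge t_*^2$, and let $n$ be the number of $R_2$-first points of
$\xi_s\cap\tilde\xi^x_t$. Then $\tau_{s+t}(x)=\P(n\ge1)$, and
$0\le n-\ind\{n\ge1\}\le n(n-1)$. Lemma~\ref{l:local}(b) gives
$\E n=q(\tau_s*\tau_t)(x)+\delta_2T^{-2}$. By Lemma~\ref{l:L2},
\[
\E n(n-1)\le\textstyle\sum'\tau_s(y,y')\tau_t(y-x,y'-x)=\tO(gm^3)v^{-2}.
\]
Since $gm^2\le Cg^{2/3}$, the supremum bound follows. If $T<t_*^2$, let $n$
count all intersection points and use Lemma~\ref{l:bare} instead.

For the weighted sum, use the supremum bound when $|x|\le\ell^2\sqrt v$.
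Otherwise use $|E|\le\tau_s*\tau_t$ and \eqref{e:tail}. Summing over $x$ with
$s=t=T/2$ gives \eqref{e:qm}.
\end{proof}

Let $A,B,B'$ be independent with laws $Q_r,Q_u,Q_u$. Let
$\cE=\{\cO\cap\Lambda(R_2)=\vn\}$, let $\cN$ be the set of $R_2$-first points
of $\cO$, and write $\langle Z\rangle=\sum_eJ(e)\E[\ind_\cE Z]$.

\begin{lem}\label{l:vertex}
For $T\ge t_*^2$ and $r,u\in[T/N_2,T]$,
\[
\langle|\cN|\rangle=\tO(Vgm),\qquad
\langle|\cN|(|\cN|-1)\rangle=\tO(Vg^2m^2).
\]
Consequently, for $u,t-u\ge T/N_2$ and $t\le T$,
\begin{equation}\label{e:V2}
V_2=V[1+\tO(gm)],\quad\|F_u-\bar F^2_u\|_1=\tO(gm)Vm^3,\quad
\|F_u\|_1=Vm^3[1+\tO(\eta)].
\end{equation}
\end{lem}

\begin{proof}
We sum over $j=1$ or $2$ marked points of $\cN$, and over the choice of which
of $e+B$ and $e+B'$ contains each. On $\cE$, these points and $o$ are more than
$R_2$ apart. We keep this restriction and weaken $\cE$ to
$\cO\cap\Lambda(R_3)=\vn$.

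Suppose one of the three sets carries $j'$ marked points. By
Lemma~\ref{l:local}(b),(c), its picture at $o$ can be replaced by an
independent picture with law $Q^{(3)}$, with error $\delta_3T^{j'}$ summed over
these points. Do this for the three sets in turn. When replacing $A$, bound the
other two factors by Lemma~\ref{l:sep}. When replacing $B$ or $B'$, bound the
factor for $A$ by Lemma~\ref{l:sep}, and sum the remaining factor using
\eqref{e:mom}. Each error is at most $\delta_3T^jg^{-C}R_2^{-2j}=\delta_3$.

What remains is $2\sum_eV_3(e)$ times, respectively,
\[
\textstyle\sum'\rho_r(z)\rho_u(z-e),\qquad
\sum'\rho_r(z,z')\big[\rho_u(z-e,z'-e)+\rho_u(z-e)\rho_u(z'-e)\big],
\]
where both the shifted and the unshifted points are separated. The
Cauchy--Schwarz inequality, Lemma~\ref{l:L2} and \eqref{e:prov} give the two
bounds. Since $\langle1\rangle=V_2+\delta_2$, and
$V=\langle\ind\{\cN=\vn\}\rangle$ when $r=u=T/2$, \eqref{e:V2} follows from
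\eqref{e:Fmass}, \eqref{e:win} and \eqref{e:Fbar}.
\end{proof}

\begin{proof}[Proof of \eqref{e:prov}]
Let $T'$ be the largest dyadic time below $R_3^2$. It lies in the window. If
$T'<t_*^2$, then $h\le2$, so $V_3\le3\le C_*V$. Also $q_3\le1$, and
$m=1+\tO(\eta)$ by \eqref{e:qm} at $T'$ and \eqref{e:win}.

If $T'\ge t_*^2$, the preceding lemmas hold at $T'$ by induction. Apply
Lemma~\ref{l:local}(b) at scale $T'$ and level $2$ to the initial set
$\xi_{T-T'}$, and at scale $T$ and level $3$ to $\{o\}$. Both describe $Q_T$.
So $Q^{(3)}$, restricted to the smaller ball, is within $\delta_2$ of the
measure $Q^{(2)}$ of scale $T'$. The events defining $q_i$ and $V_i$ shrink as
the radius grows. Hence
\[
V_3\le V_2(T')+\delta_2\le2V(T')\le C_*V,\qquad q_3\le q_2(T')+\delta_2,
\]
where $C_*$ comes from (H2) alone. In both cases, \eqref{e:qm} at $T'$ and
\eqref{e:win} give
\begin{equation}\label{e:q3}
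q_3m\le1+\tO(\eta),
\end{equation}
which is less than $2$.
\end{proof}

\section{The flow to second order}\label{s:flow}
In this section we prove Proposition~\ref{p:flow}. If $T<t_*^2$,
Lemma~\ref{l:semi} shows that $a(2T)$ and $b(2T)/b(T)$ are $1+\tO(g^{2/3})$.
There are $\tO(1)$ such steps, and $V(2T)=2+O(L^{-1})$ by Lemma~\ref{l:bare}.
This proves the first assertion.

From now on in this section, $T\ge t_*^2$ and $t\in\{T/2,T\}$. We expand at
both values of $t$ with the same radii, so that the unknown short-distance
constants cancel.

\subsection{The loop}
Let $\|F\|_*^2=\sum_{|z|>R_1/2}(\sum_y|F(y,y+z)|)^2$, and define
\[
H_t(y,y')=Vm^3\int_{T/N_2}^tp_{2bu}(y'-y)\,
p_{b(t-u/2)}\Big(\frac{y+y'}2\Big)du .
\]

\begin{lem}\label{l:gauss}
$\|H_t\|_*=\tO(Vm^3/b)$ and
$\|\tau_t(\cdot,\cdot)-H_t\|_*=\tO(g^{3/10})Vm^3/b$.
\end{lem}

\begin{proof}
The first bound follows from $\|p_{2bu}\|_2\le C/(bu)$. For the second,
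\eqref{e:branch} and \eqref{e:Fbar} give
\[
\tau_t(\cdot,\cdot)=\int_{T/N_2}^{t-T/N_2}(F_u\wedge\bar F^2_u)\,du+E,\qquad
0\le E\le\tau_t(\cdot,\cdot),\quad\|E\|_1\le\delta_2T.
\]
By Lemma~\ref{l:sep}, $\|E\|_*^2\le\delta_2Tg^{-C}R_1^{-2}=\delta_2$.

By \eqref{e:V2} and \eqref{e:win}, $F_u\wedge\bar F^2_u$ is within
$\tO(\eta)Vm^3$, in $\ell^1$, of
\[
Vm^3\sum_wp_{b(t-u)}(w)\,p_{bu}(y-w)\,p_{bu}(y'-w).
\]
Up to the lattice error, this is the integrand of $H_t$. For both functions,
the sum over $y$ at fixed $y'-y$ is at most $CVm^3(bu)^{-2}$. Their difference
therefore has $*$-norm $\tO(\eta^{1/2})Vm^3/(bu)$. Now integrate over $u$. The
part of $H_t$ with $u>t-T/N_2$ has norm $\delta_2$.
\end{proof}

Define $\chi(u,u')$ by
\[
\sum_{|z|>R_1}p_{2bu}(z)p_{2bu'}(z)=\frac{\chi(u,u')}{16\pi^2b^2(u+u')^2}.
\]
Then $\chi=\sum_{|z|>R_1}p_s(z)$ with $s=2buu'/(u+u')$, so that
$|1-\chi|\le C(1\wedge R_1^2/(u\wedge u'))$. With integrals over
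$[T/N_2,t]^2$, put
\[
I(t)=\iint\frac{\chi\,du\,du'}{(u+u')^2}=\tO(1),\qquad
\Pi_t(x)=\iint\frac{\chi\,du\,du'}{(u+u')^2}\,p_{b(2t-(u+u')/2)}(x).
\]
Direct integration gives
\begin{equation}\label{e:log2}
I(T)-I(T/2)=\log2+\delta_1,\qquad
\iint_{[T/N_2,T]^2}\frac{\chi\,du\,du'}{u+u'}=2T(\log2+\delta_1).
\end{equation}
Let $W_t(x)=\sum_{|y-y'|>R_1}\tau_t(y,y')\tau_t(y-x,y'-x)$. By
Lemma~\ref{l:gauss}, the Cauchy--Schwarz inequality and the definition of $G$,
\begin{gather}
\|W_t-2Gm^3\Pi_t\|_1=\tO(g^{3/10})Gm^3,\label{e:W}\\
\sum_{|z|>R_1}\rho_t(z)\rho_t(z-e)=2Gm[I(t)+\tO(g^{3/10})]\qquad(|e|\le2L).
\label{e:rr}
\end{gather}

\subsection{Mass and variance}
Let $\mathcal P$ be the set of $R_2$-first points of $\xi_t\cap\tilde\xi^x_t$.
Let $n_1$ be the number of $R_1$-first points of $\mathcal P$, and let $n_2$ be
the number of unordered pairs in $\mathcal P$ at distance more than $R_1$. If
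$|\mathcal P|\le2$, then $n_1-n_2=\ind\{\mathcal P\ne\vn\}$. Hence
\[
\big|\ind\{\mathcal P\ne\vn\}-n_1+n_2\big|\le C\binom{|\mathcal P|}3 .
\]
By Lemma~\ref{l:L2}, the expectation of the right side, summed over $x$, is at
most $Cm^2\sum'\rho_t(z,z')^2=\tO(g^{3/2})m$.

Whether a point counts towards $n_1$ depends only on the two level-$1$ pictures
at that point. Thus $\E n_1=\tilde q\,\tau_t*\tau_t$ up to $\delta_1$ in
$\ell^1$, where $\tilde q\in[0,1]$ does not depend on $t$. By
Lemma~\ref{l:local}(c) at level $2$, $\E n_2=\frac12q^2W_t$ in $\ell^1$, up to
an error $\delta_2T\sup_{|z|>R_1}\rho_t(z)=\delta_2$.

Both $qm$ and $m(2t)/m$ are $1+O(\eta)$, by Lemma~\ref{l:semi}. Dividing by
$m(2t)$ and using \eqref{e:W}, we arrive at
\begin{equation}\label{e:oneloop}
f_{2t}=\tilde q\,a(2t)\,f_t*f_t-G\,\Pi_t+E,\qquad\|E\|_1=\tO(g^{13/10}).
\end{equation}
The other terms have exponential tails as in \eqref{e:tail}, so also
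$\sum_x|x|^2|E(x)|=\tO(g^{13/10})v$.

Summing \eqref{e:oneloop} over $x$ gives
$\tilde q\,a(2t)=1+GI(t)+\tO(g^{13/10})$. Taking the ratio of the cases $t=T$
and $t=T/2$ proves the first equation of \eqref{e:flow}. Next take $t=T$,
multiply \eqref{e:oneloop} by $x_1^2-2v$, and sum. The convolution term
vanishes, and \eqref{e:log2} gives
\[
v(2T)-2v=\frac{Gb}2\iint\frac{\chi\,du\,du'}{u+u'}+\tO(g^{13/10})v
=v\,[G\log2+\tO(g^{13/10})].
\]
This proves the second equation.

\subsection{Branching rate}
Use the notation of Lemma~\ref{l:vertex} with $r=u=t$, so that
$V(2t)=\langle\ind\{\cN=\vn\}\rangle$. We have
\[
\big|\ind\{\cN=\vn\}-\ind\{\cN\cap\Lambda(R_1)=\vn\}
+|\cN\setminus\Lambda(R_1)|\big|\le|\cN|(|\cN|-1).
\]
The right side contributes $\tO(g^{5/3})V$. The event $\cE$ and the second
indicator depend only on the level-$1$ pictures at $o$. That term therefore
contributes $\tilde V+\delta_1$, with $\tilde V$ independent of $t$.

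Consider $z\in A\cap(e+B)$ with $|z|>R_1$. By Lemma~\ref{l:sep}, the
independent set $e+B'$ misses $z+\Lambda(R_2)$ except with probability
$\delta_2$. When it does, $z\in\cN$ if and only if $z$ is $R_2$-first in
$A\cap(e+B)$. The same holds with $B$ and $B'$ exchanged. Now apply
Lemma~\ref{l:local}(b),(c) at level $2$, bounding the errors as in
Lemma~\ref{l:vertex} with $R_1$ in place of $R_2$. This gives
\[
\langle|\cN\setminus\Lambda(R_1)|\rangle
=2q\sum_eV_2(e)\sum_{|z|>R_1}\rho_t(z)\rho_t(z-e)+\delta_2
=4VG\,[I(t)+\tO(g^{3/10})],
\]
by \eqref{e:qm}, \eqref{e:V2} and \eqref{e:rr}. Hence
$V(2t)=\tilde V-4VGI(t)+\tO(g^{13/10})V$. Subtracting the two cases proves the
third equation of \eqref{e:flow}. \qed

\section{Inductive argument}\label{s:ind}
We now prove Proposition~\ref{p:adv}. Write $\varepsilon$ for a bound of the
form $\tO(g^{2/3})$, and note that $\varepsilon=o(\eta)$.

\subsection{Advancement of (H3) and the recursion for $\kappa$}
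Let $\Phi(t)$ be either $\log(qm(t))$ or $v(t)/v(T)$, and let
$\Psi(t)=\Phi(t)-t\Phi(T)/T$. Lemma~\ref{l:semi} gives
$|\Psi(s+t)-\Psi(s)-\Psi(t)|\le\varepsilon$ for $s,t\in[T/2,T]$. Hence
$\Psi(T)=0$, $|\Psi(T/2)|\le\varepsilon$, and
\[
|2\Psi(\tfrac{s+t}2)-\Psi(s)-\Psi(t)|\le2\varepsilon .
\]
Every point of $[T/2,T]$ is the midpoint of an endpoint and another point of
the interval. So $\sup|\Psi|\le\frac12\sup|\Psi|+2\varepsilon$ there. By
doubling, $\Psi=O(\varepsilon)$ on $[T/2,2T]$. With \eqref{e:qm}, this says
\[
\log(qm(t))=2\kappa(T)\,t/T+O(\varepsilon),\qquad b(t)=b\,[1+O(\varepsilon)]
\qquad(T/2\le t\le2T).
\]
The first bound of (H3) follows, as does
$\kappa(2T)=2\kappa(T)+O(\varepsilon)$.

Let $t\in[T,2T]$ and $s=t/2$. Define
\[
\varphi_t(k)=\hat f_t\big(k/\sqrt{v(t)}\big),\qquad
\Delta(t)=\sup_{k\ne0}|k|^{-4}\big|\varphi_t(k)-\e^{-|k|^2/2}\big|.
\]
Both $\varphi_t(k)$ and $\varphi_s(k/\sqrt2)^2$ are characteristic functions of
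symmetric laws with identity covariance. By Lemma~\ref{l:semi} and the moment
bound in (H3), their difference has fourth derivatives $O(\varepsilon)$ for
$|k|\le1$, and is $O(\varepsilon|k|)$ for $|k|\ge1$. It is therefore
$O(\varepsilon|k|^4)$, and
\[
\Delta(t)\le\tfrac12\Delta(t/2)+C\varepsilon .
\]
This recursion holds at all earlier scales too. The same comparison, using
\eqref{e:brw}, gives $\Delta\le C/L$ on $[L/2,L]$. Thus
$\Delta(t)\le C/t+C\varepsilon=o(\eta)$, and likewise for $\Delta(s)$. With
$p=p_{v(s)}$, Fourier inversion gives
\[
\|f_s*f_s-p*p\|_\infty\le2\|(f_s-p)*p\|_\infty+\|f_s-p\|_1\|f_s-p\|_\infty
\le\big[C\Delta(s)+\tO(\eta^2)\big]v^{-2}.
\]
By Lemma~\ref{l:semi}, $\|f_t-p_{v(t)}\|_\infty=o(\eta)v^{-2}$. This is the
second bound of (H3).

For the third, use $f_t\le Cm\,f_s*f_s$. With \eqref{e:tail} it gives
$\|f_t-p_{v(t)}\|_1=\tO(\eta)$. Since $4/3<\sqrt2$, it also gives
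$\sum_xf_t(x)\e^{4x_1/(3\sqrt{v(t)})}\le Cm$. By H\"older's inequality,
\[
\sum_xf_t(x)\e^{x_1/\sqrt{v(t)}}\le\e^{1/2}+o(1)+\tO(\eta^{1/4}m^{3/4})<2,
\]
because $\eta m^3\le Cg^{1/10}+C(h/T)^{1/2}$.

\subsection{Advancement of (H4) and proof of Theorem~\ref{t:surv}}
\label{s:surv}
\begin{lem}\label{l:lap}
Let $t\in[T/2,T]$ and $Z=Vm^2t/2$. For fixed $\alpha>0$,
\begin{equation}\label{e:lap}
\E\big[1-\e^{-\alpha|\xi_t|/Z}\big]=\frac mZ\Big[\frac\alpha{1+\alpha}+o(1)\Big].
\end{equation}
Moreover, for $u\in[T/N_1,T]$,
\begin{equation}\label{e:min}
\theta(t+u)\le\E\big[1\wedge q\,\theta(u)|\xi_t|\big]+o(1/T).
\end{equation}
\end{lem}

\begin{proof}
Let $\Gamma_r$ be the rate of the predictable quadratic variation of
$X_r=\sum_yM^y_r$, so that $\E X_r=m(t)$ and $\E\Gamma_r=\|F_{t-r}\|_1$. We
claim that
\begin{equation}\label{e:lln}
\E\big|X_r-|\xi_r|\big|=o(m),\qquad
\E\big|\Gamma_r-Vm^2|\xi_r|\big|=o(Vm^3).
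\end{equation}
If $T<t_*^2$, then $X_r\le m(t-r)|\xi_r|$ and
$\Gamma_r\le(1+\lambda)m(t-r)^2|\xi_r|$. In each inequality the two
expectations differ by $o(1)$, by Lemma~\ref{l:bare} and \eqref{e:qm}. This
proves the claim for all $r$.

If $T\ge t_*^2$, we prove the claim for $r,t-r\ge T/N_2$. Define
\[
w(A)=Q^{(2)}\{B:o\text{ is $R_2$-first in }A\cap B\}.
\]
Counting $R_2$-first points gives
$X_r\le m(t-r)\sum_{x\in\xi_r}(w(\xi_r-x)+\delta_2)$. By
Lemma~\ref{l:local}(d), this is $q\,m(t-r)|\xi_r|$ up to $\delta_2$ in $L^1$.
In the same way, weakening $\cO=\vn$ to $\cE$ bounds $\Gamma_r$ by
$V_2m(t-r)^2|\xi_r|$, up to $\delta_2$ in $L^1$. The expectations match by
\eqref{e:qm} and \eqref{e:V2}, which proves \eqref{e:lln}. The excluded times
$r$ will contribute a negligible amount, since they have total length $2T/N_2$
and $\E\Gamma_r\le g^{-C}$.

Define $\gamma(r)$ by $1/\gamma(r)=Z/\alpha+Vm^2(t-r)/2$, so that
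$\gamma'=Vm^2\gamma^2/2$. The jumps of $\gamma X$ are
$O(\alpha m/Z)=o(1)$. Hence
\[
\frac d{dr}\E\big[1-\e^{-\gamma X_r}\big]
=\frac{\gamma^2}2\,\E\Big[\e^{-\gamma X_r}
\big(Vm^2X_r-\Gamma_r[1+o(1)]\big)\Big].
\]
By \eqref{e:lln}, the integral over $[0,t]$ is
$o(tZ^{-2}Vm^3)=o(m/Z)$. Since $X_0=m(t)$ and $X_t=|\xi_t|$, this proves
\eqref{e:lap}.

If $T<t_*^2$, \eqref{e:min} is a union bound. Otherwise condition on
$\xi_t=A$, and count the $R_2$-first points of $A\cap S_u$.
Lemma~\ref{l:local}(a) gives
\[
\P(\xi^A_u\ne\vn)\le1\wedge
\Big(\theta(u)\sum_{x\in A}w(A-x)+\frac{\delta_2|A|}u\Big).
\]
Now average over $A$ and apply Lemma~\ref{l:local}(d).
\end{proof}

We use the inequality $1\wedge x\le(1-\e^{-nx})/(1-\e^{-n})$, valid for
$x\ge0$ and $n>0$. Take $t=u=T$ and $n=1$. By (H4), $q\theta(T)\le CK/Z$. So
Lemma~\ref{l:lap} with $\alpha=CK$ gives, for $L$ large given $K$,
\[
\theta(2T)\le2m/Z\le C'h^{1/2}/T .
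\]
The constant $C'$ does not depend on $K$. Choosing $K\ge2C'$, and large enough
for Proposition~\ref{p:init}, advances (H4).

\begin{proof}[Proof of Theorem~\ref{t:surv} assuming Proposition~\ref{p:adv}]
At $\lc$, $H(T)$ holds for all $T$. With $A_3=1/(A_1A_4)$, we have
$m/Z=[A_3+o(1)]h(t)^{1/2}/t$. Letting $\alpha\to\infty$ in \eqref{e:lap} gives
$\liminf\theta(t)Z/m\ge1$.

For fixed $\epsilon\in(0,1)$, (H4) gives $q\theta(\epsilon t)\le\alpha/Z$ for
some $\alpha=\alpha(\epsilon)$. Lemma~\ref{l:lap} then yields
\[
\limsup_{t\to\infty}\theta((1+\epsilon)t)\,Z/m\le(1-\e^{-n})^{-1}
\qquad(n>0).
\]
Letting $n\to\infty$ and $\epsilon\to0$ proves that $\theta(t)Z/m\to1$.
Dividing \eqref{e:lap} by $\theta(t)$ identifies the limit of the conditional
Laplace transform as $1/(1+\alpha)$.
\end{proof}

\subsection{Advancement of (H5)}
Let $u\in(T/8,T/4]$ with $u\ge t_*$, and let
$X=\log(u/s)\in[\ell(u)^3,\ell(u)^{65}]$. We cut $[s,u]$ into many steps and
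show that the transition kernel of each step is close to rank one. Put
\[
n=\lfloor\sqrt X\rfloor-1,\quad M=\e^{X/(n+1)},\quad s_j=sM^j,\quad
r_j=s_j\sqrt M,\quad t_j=s_{j+1}-2s_j-r_j .
\]
Then $s_{n+1}=u$ and $\sqrt X\le\log M\le2\sqrt X$, so $M^{-c}=\delta_1$. All
these times lie in the window. For $0\le j\le n$ and finite nonempty $A$,
define
\begin{gather*}
P_j(A,\cdot)=\mu^A_{s_{j+1}-s_j},\qquad
\zeta_j(A)=\E|\xi^A_{s_j}|/m\le C|A|,\\
\psi_j(y)=\max\big\{\tau_{r_j}(y-y'):|y'|\le M^{1/8}\sqrt{v(s_j)}\big\},\qquad
\nu_{j+1}=\frac1m\sum_y\psi_j(y)\,\mu^y_{t_j}.
\end{gather*}
Define $\zeta_{n+1}$ in the same way. The shifts $y'$ are at most
$CM^{-1/8}\sqrt{v(r_j)}$. So \eqref{e:win} and \eqref{e:tail} give
$\|\psi_j\|_1=m[1+\tO(\eta)]$, and $\psi_j$ has tails as in \eqref{e:tail}.
Below, $\alpha$ denotes either $\mu_{s_j}$ or, if $j\ge1$, $\nu_j$. In both
cases $\int|A|^k\,d\alpha\le g^{-C}s_j^{k-1}$ for $k=1,2$.

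\paragraph{Step 1: two rank-one upper bounds.}
Let $T'$ be the dyadic time in $[s_{j+1},2s_{j+1})$. Let $\bar q$ be the
constant $q_3$ of scale $T'$ if $T'\ge t_*^2$, and $\bar q=1$ otherwise. By
\eqref{e:q3} or \eqref{e:qm}, $\bar qm\le1+\tO(\eta)$. We claim that, for
$\omega\in\{1,\bar q\}$,
\begin{equation}\label{e:dom}
\sum_{A,A'}\alpha(A)\big(P_j(A,A')-\omega^2m^2\zeta_j(A)\nu_{j+1}(A')\big)_+
\le\frac1{s_{j+1}}\begin{cases}g^{-C}M^{-1/2},&\omega=1,\\
\delta_1,&\omega=\bar q.\end{cases}
\end{equation}

Run the process from $A$ for time $s_j+r_j$, reaching a set $B$, and then for
time $t_j$. Suppose that no two disjoint paths from $B$ survive the second
period. By (D), the final state then equals the set of descendants of any
surviving point of $B$. By the BK inequality, the exceptional event has
$\alpha$-mass at most
$g^{-C}r_j\theta(t_j)^2\le g^{-C}M^{-1/2}/s_{j+1}$. Summing over the surviving
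points of $B$ gives, with $\omega=1$ and up to this error,
\begin{equation}\label{e:d1}
P_j(A,\cdot)\le\omega\sum_y\P(y\in\xi^A_{s_j+r_j})\,\mu^y_{t_j}.
\end{equation}
By \eqref{e:dual}, again with $\omega=1$,
\begin{equation}\label{e:d2}
\P(y\in\xi^A_{s_j+r_j})\le\omega\sum_{y'}\P(y'\in\xi^A_{s_j})\,
\tau_{r_j}(y-y').
\end{equation}
If $T'\ge t_*^2$, we may instead sum only over $R_3$-first points, at scale
$T'$, in both inequalities. Lemma~\ref{l:local}(a),(b) applies because
$2M\le N_3$. It gives \eqref{e:d1} with $\omega=\bar q$ and additional error
$\delta_3|A|/s_{j+1}$. It also gives \eqref{e:d2} with $\omega=\bar q$ and
error $\delta_3|A|$, summed over $y$.

Finally, the right side of \eqref{e:d2} is at most
$\omega m\zeta_j(A)\psi_j(y)$, apart from the terms with
$|y'|>M^{1/8}\sqrt{v(s_j)}$. By \eqref{e:tail}, these terms have total
$\alpha$-mass at most $g^{-C}\exp(-cM^{1/8})$. Since
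$\|\mu^y_{t_j}\|\le g^{-C}/s_{j+1}$, \eqref{e:dom} follows.

\paragraph{Step 2: each kernel is close to rank one.}
We have $\alpha P_j\zeta_{j+1}^2\le g^{-C}s_{j+1}$. By the Cauchy--Schwarz
inequality, the left side of \eqref{e:dom} with an extra weight
$\zeta_{j+1}(A')$ is at most $g^{-C}M^{-1/4}$ for $\omega=1$, and at most
$\delta_1$ for $\omega=\bar q$. Define $P'_j$ and $k_j\in[0,m^2]$ by
\[
P'_j(A,A')=P_j(A,A')\wedge m^2\zeta_j(A)\nu_{j+1}(A')
=\zeta_j(A)\,k_j(A,A')\,\nu_{j+1}(A'),
\]
and let $\pi_j(A)=\zeta_j(A)\nu_j(A)$. For $1\le j\le n-1$, the Markov property
and \eqref{e:win} give
\begin{gather*}
\|\pi_j\|=m^{-2}\|\psi_{j-1}\|_1\,m(t_{j-1}+s_j)=1+\tO(\eta),\\
\nu_jP_j\zeta_{j+1}=m^{-2}\|\psi_{j-1}\|_1\,m(t_{j-1}+2s_{j+1}-s_j)=1+\tO(\eta).
\end{gather*}
The first line also holds for $j=n$. With respect to $\pi_j\otimes\pi_{j+1}$,
the weighted bound for $\omega=1$ shows that $\int k_j=1+\tO(\eta)$. The one
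for $\omega=\bar q$ shows that $\int(k_j-1)_+=\tO(\eta)$. Therefore
$\int|k_j-1|=\tO(\eta)$, and
\begin{equation}\label{e:HS}
\int(k_j-1)^2=\tO(\eta m^2)=\tO(g^{4/15})=o(1).
\end{equation}

\paragraph{Step 3: multiplying the kernels.}
Let $\mathsf K_j:L^2(\pi_{j+1})\to L^2(\pi_j)$ be the operator with kernel
$k_j$, and write $\mathsf s_1\ge\mathsf s_2$ for the two largest singular
values of an operator. By \eqref{e:HS}, $\mathsf s_1(\mathsf K_j)\le2$ and
$\mathsf s_2(\mathsf K_j)=o(1)$. The product $\mathsf s_1\mathsf s_2$ is the
norm of the second exterior power, and so is submultiplicative. Hence
$\mathsf K=\mathsf K_1\cdots\mathsf K_{n-1}$ satisfies
\[
\mathsf s_2(\mathsf K)^2\le\prod_{j=1}^{n-1}
\mathsf s_1(\mathsf K_j)\,\mathsf s_2(\mathsf K_j)\le\e^{-2n}.
\]
That is, $\mathsf K$ is within $\e^{-n}$ of a rank-one operator.

The law of $(\xi_s,\xi_u)$ on $\{\xi_u\ne\vn\}$ is
$\Xi(A,A')=\mu_s(A)(P_0\cdots P_n)(A,A')$. Let $\Xi'$ be the same expression
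with every $P_j$ replaced by $P'_j$. For $j<n$, the probability of surviving
from $A$ at time $s_{j+1}$ until time $u$ is at most
$m\zeta_{j+1}(A)\theta(u-2s_{j+1})$. Telescoping, and using \eqref{e:dom} and
its weighted version with $\omega=1$ and $\alpha=\mu_{s_j}$, we obtain
\[
\|\Xi-\Xi'\|\le ng^{-C}M^{-1/4}/u .
\]
On the other hand,
\[
\Xi'(A,A')=\mu_s(A)\,\zeta_0(A)\,\nu_{n+1}(A')\,
\big\langle k_0(A,\cdot),\mathsf Kk_n(\cdot,A')\big\rangle_{L^2(\pi_1)}.
\]
Here $k_0,k_n\le m^2$, $\mu_s\zeta_0\le C$ and $\|\nu_{n+1}\|\le g^{-C}/u$. So
$\Xi'$ is within $g^{-C}\e^{-n}/u$, in $\ell^1$, of a product of a function of
$A$ and a function of $A'$.

A probability distribution within $\epsilon$ of such a product is within
$4\epsilon$ of the product of its marginals. Dividing by
$\|\Xi\|=\theta(u)\ge g^C/u$, we conclude that
\[
\mix(s,u)\le g^{-C}\big(nM^{-1/4}+\e^{-n}\big)\le\exp(-X^{1/3}),
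\]
since $\sqrt X\ge\ell(u)^{3/2}$. This advances (H5). The proof of
Proposition~\ref{p:adv} is complete, and with it the proofs of
Theorems~\ref{t:main} and \ref{t:surv}. \qed

\end{document}
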